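\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{section}

\newcommand{\GA}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\Rel}{\mathsf{R}}
\newcommand{\OA}{\mathsf{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
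\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\supp}{supp}

\title[The sharp index bound]{Outer automorphisms of orbit relations of
$C^1$ lattice actions: the sharp index bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Rel$ be the orbit relation of a free, ergodic, irreducible, aperiodic
action of a higher rank lattice $\GA\subset G$ by $C^1$ diffeomorphisms of a
compact manifold $X$, preserving an arbitrary probability measure. We prove
that the classes of the transformations normalizing the action form a subgroup
of index at most $1+\dim X/\dim G$ in $\Out\Rel$. This is the bound proposed by
Furman, who proved a quadratic one. It is sharp, and equality forces the action
to be a finite extension of a product of homogeneous spaces of $G$. The bound
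also holds with the dimension of the measure in place of $\dim X$. The proof
shows that measurable equivariant maps to homogeneous spaces have linear
tangent maps.
\end{abstract}

\maketitle

\section{Introduction and Statement of the Main Results}

Consider a measure preserving action of a countable group $\GA$ on a standard
probability space $(X,\mu)$, with orbit relation $\Rel_{X,\GA}$. The measure
preserving transformations that permute the orbits form a group
$\Aut\Rel_{X,\GA}$. Dividing by those that fix almost every orbit gives the
\emph{outer automorphism group} $\Out\Rel_{X,\GA}$. Its obvious elements are
the classes $[T]$ of the maps satisfying $T(\ga x)=\tau(\ga)T(x)$ for some
$\tau\in\Aut\GA$. They form a subgroup $\OA^*(X,\GA)$, and this paper is about
its index. We use the following conventions.

\begin{itemize}
\item $G=\prod G_i$ is a connected, center-free, semi-simple real Lie group of
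real rank at least two, with non-compact simple factors $G_i$ and Lie algebra
$\fg=\bigoplus\fg_i$. A \emph{higher rank lattice} is an irreducible lattice
$\GA\subset G$.
\item An action of $\GA$ is \emph{irreducible} if each $G_i$ is ergodic on the
induced $G$-space. For simple $G$ this just means ergodic. It is
\emph{aperiodic} if all finite index subgroups of $\GA$ are ergodic.
\item A \emph{$C^1$ action} $(X,\mu,\GA)$ is an action by $C^1$ diffeomorphisms
of a Riemannian manifold $X$, preserving a Borel probability measure $\mu$, such
that $x\mapsto\log\|D_x\ga\|$ is in $L^1(\mu)$ for all $\ga$. The last condition
is automatic for compact $X$. No regularity of $\mu$ is assumed.
\item $\dim\mu$ is the infimum of those $\delta$ for which, along some sequence
$r\to0$, a set of measure $1-o(1)$ can be covered by at most $r^{-\delta}$ balls
of radius $r$. Thus $\dim\mu\le\dim X$.
\end{itemize}

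Following Gefter's first examples \cite{Ge}, Furman \cite[Thms 1.1, 1.2]{Fu}
studied free, ergodic, irreducible, aperiodic actions of higher rank lattices.
He showed that $n+1$ distinct cosets of $\OA^*(X,\GA)$ produce $n$ independent
measurable quotients of the form $G/\GA'$. For $C^1$ actions on compact
manifolds a comparison of entropies then gave him
\[
 [\Out\Rel_{X,\GA}:\OA^*(X,\GA)]\le 1+W_G(\dim X),\qquad W_G(d)\le d^2/8,
\]
where $W_G$ is defined by the representations of $G$ \cite[Cor.~1.3]{Fu}. In the
remark after that corollary he proposed $1+\dim X/\dim G$ as the right bound.
We prove this, and describe the case of equality.

\begin{thm}\label{T:main}
Let $\GA\subset G$ be a higher rank lattice and let $(X,\mu,\GA)$ be an
essentially free, ergodic, irreducible, aperiodic $C^1$ action. Then
\begin{equation}\label{e:main}
 [\Out\Rel_{X,\GA}:\OA^*(X,\GA)]\ \le\ 1+\frac{\dim\mu}{\dim G}
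 \ \le\ 1+\frac{\dim X}{\dim G}.
\end{equation}
If the index equals $1+n$ with $n=\dim X/\dim G$, then $(X,\mu,\GA)$ is a
finite-to-one measurable extension of the diagonal action on
$\prod_{j=1}^n G/\GA_j$ with Haar measure, where each $\GA_j$ is the image of
$\GA$ under an automorphism of $G$.
\end{thm}

The bound is attained for every $\GA$ and every $n\ge1$, since for
$X=(G/\GA)^n$ the index is $n+1$ \cite[Thm~1.9]{Fu}.

More can be said when every $G_i$ has real rank at least two. Let $\tilde G$ be
the algebraically simply connected cover of $G$ and $\tilde\GA$ the preimage of
$\GA$. Zimmer's cocycle superrigidity theorem \cite{Zi}, in the form given by
Fisher and Margulis \cite[\S1]{FM}, provides a measurable frame in which
\begin{equation}\label{e:FM}
 D_x\ga=\mathsf r(\ga)\,c(\ga,x)\qquad(\ga\in\tilde\GA).
\end{equation}
Here $\mathsf r$ is a representation of $\tilde G$ of dimension $\dim X$, and
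$c$ takes values in a compact group centralizing $\mathsf r(\tilde G)$.

\begin{thm}\label{T:mult}
In the situation of Theorem~\ref{T:main}, assume that every $G_i$ has real rank
at least two. Let $m$ be the largest number of copies of the adjoint
representation $\fg$ whose direct sum embeds in $\mathsf r$. Then
\[
 [\Out\Rel_{X,\GA}:\OA^*(X,\GA)]\le 1+m.
\]
\end{thm}

So if $\mathsf r$ does not contain $\fg$, then $\Out\Rel_{X,\GA}=\OA^*(X,\GA)$,
however large the dimension and the entropy may be.

Without aperiodicity there are further obvious outer automorphisms. Let
$\OA^{\rm v}(X,\GA)$ be the group generated by the classes $[T]$ for which
$T(\ga x)=\tau(\ga)T(x)$ holds on $\GA'\times X'$. Here $\tau:\GA'\to\GA''$ is an
isomorphism between finite index subgroups of $\GA$, and $X'$ is a
$\GA'$-invariant set of positive measure.

\begin{thm}\label{T:periodic}
Theorems~\ref{T:main} and~\ref{T:mult} hold without the aperiodicity assumption,
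with $\OA^{\rm v}(X,\GA)$ in place of $\OA^*(X,\GA)$.
\end{thm}

The source of \eqref{e:main} is a statement that involves neither higher rank
nor property~(T). The \emph{linear part} of an affine map
$h\Lambda\mapsto t\,a(h)\Lambda$ of a homogeneous space $H/\Lambda$ is the
automorphism $\Ad(t)\circ da$ of the Lie algebra $\fh$.

\begin{thm}\label{T:factor}
Let a finitely generated group $\GA$ act by affine maps on $H/\Lambda$, where
$\Lambda$ is a lattice in a connected Lie group $H$. Assume that the linear
parts preserve no probability measure on the projective space $\bP(\fh)$. If
$H/\Lambda$ with Haar measure is a measurable quotient of an ergodic $C^1$ action
$(X,\mu,\GA)$, then $\dim H\le\dim\mu$.
\end{thm}

\begin{rems}
(a) Entropy weights each direction by its Lyapunov exponent. A representation
of large highest weight has much more entropy per dimension than $\fg$, so the
entropy comparison in \cite{Fu} does not give \eqref{e:main}.

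(b) Rodriguez Hertz and Wang \cite{RW} recently found homogeneous models for
real-analytic actions on compact manifolds that preserve an ergodic volume, when
all $G_i$ have rank at least two. They announce the same for arbitrary invariant
measures. For such actions this reduces our questions to homogeneous dynamics.
Their method needs analytic linearizing charts and excludes rank one factors.
We use neither such charts nor stable manifolds.

(c) Irreducibility of the action is inherited from \cite{Fu} and is used only in
Section~\ref{S:quotients}. We do not remove it.

(d) Several ideas below come from elsewhere. Section~\ref{S:quotients} is
Furman's argument. Averaging magnifications of a measure over scales, and the
invariance of the limit under a change of origin, are due to M\"orters and
Preiss \cite{MP}, Furstenberg \cite{F3} and Hochman \cite{H1}. Our form of this
invariance is close to that of Last and Thorisson \cite{LT}, and Hochman
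\cite{H2} has applied such limits to rigidity. Product structure and translation
invariance for measures preserved by commuting maps go back to Katok and
Spatzier \cite{KS} and Einsiedler and Katok \cite{EK}. Here the two commuting
maps are magnification and a random walk on $\GA$.
\end{rems}

\subsection*{Organization of the paper}
Section~\ref{S:gen} collects general facts and fixes the setting.
Section~\ref{S:quotients} produces homogeneous quotients from outer
automorphisms. In Section~\ref{S:scale} we show that on a typical small cube a
quotient map oscillates on a single scale. This allows us to magnify its graph
in Section~\ref{S:tangent}. Section~\ref{S:linear} shows that the limit is the
graph of a linear map. The theorems are deduced in Section~\ref{S:proofs}.

\section{Generalities}\label{S:gen}

Logarithms are to base $2$. We use Borel's density theorem in Furstenberg's
form \cite{F2}.

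\begin{lem}\label{L:Borel}
Let $\GA$ be a lattice in $G$, or in a connected finite cover of $G$, and let $E$
be a finite dimensional real representation of that Lie group. Every finite
$\GA$-invariant measure on $\bP(E)$ is carried by lines of fixed vectors. In
particular, a random vector or subspace of $E$ with $\GA$-invariant law is almost
surely invariant under the Lie group.
\end{lem}

For the rest of this section $\GA$ is any finitely generated group, and
$\rho:\GA\to\GL(\fh)$ is a representation on a Euclidean space $\fh\ne0$ such that
\begin{equation}\label{e:N}
 \rho(\GA)\ \text{preserves no probability measure on }\bP(\fh).
\end{equation}
Let $\om=(\ga_i)_{i\in\bZ}$ be independent and uniform on a finite symmetric
generating set. Let $\sigma$ be the shift and
$\rho_n=\rho(\ga_{n-1}\cdots\ga_0)$. Oseledets' theorem gives
$\fh=\fh^+(\om)\oplus\fh^-(\om)$, corresponding to the exponents $>0$ and $\le0$.
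The space $\fh^+$ depends only on the past $(\ga_i)_{i<0}$, and $\fh^-$ only on
the future $(\ga_i)_{i\ge0}$. Let $P_\om$ project onto $\fh^+$ along $\fh^-$.
We write $\om'$ for a sequence with the future of $\om$ and an independent past.

\begin{lem}\label{L:walk}
We have $\fh^+\neq0$. If $v\in\fh$ and $P_\om v=P_{\om'}v$ almost surely, then
$v=0$.
\end{lem}

\begin{proof}
Let $E^\pm$ consist of the vectors lying in $\fh^\pm(\om)$ for almost all $\om$.
These subspaces are $\GA$-invariant, because $\fh^-(\sigma\om)$ is independent of
$\ga_0$ and $\fh^+(\sigma^{-1}\om)$ is independent of $\ga_{-1}$. By symmetry of
the walk, the exponents on an invariant subspace add up to $0$. Hence $E^+=0$,
and all exponents on $E^-$ vanish. When all exponents of an i.i.d.\ product
coincide, its matrices preserve a common probability measure on projective space
(\cite[\S8]{F1}, \cite{Le}). So $E^-=0$ by \eqref{e:N}, and $\fh^+\ne0$.

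For $v$ as in the statement and almost every future, $P_\om v$ does not depend on
the past, so it lies in $E^+=0$. Thus $v\in E^-=0$.
\end{proof}

\begin{defn}
Let $(X,\mu,\GA)$ be a measure preserving action. A Borel map $u$ from $X$ to a
Euclidean space $V$ is a \emph{coordinate}, with \emph{derivative} the cocycle
$A:\GA\times X\to\GL(V)$, if for each $\ga$ there is a countable Borel partition
of $X$ (mod $0$) such that
\begin{equation}\label{e:diff}
 u(\ga x')-u(\ga x)=A(\ga,x)\bigl(u(x')-u(x)\bigr)+o\bigl(|u(x')-u(x)|\bigr)
\end{equation}
when $x$ is fixed, $x'$ lies in the piece of $x$, and $u(x')\to u(x)$.
\end{defn}

In Sections~\ref{S:scale}--\ref{S:linear} the action $(X,\mu,\GA)$ is ergodic and
the following data are given.
\begin{itemize}
\item[(H1)] An injective coordinate $u:X\to V$, $d=\dim V$, whose derivative $A$
is cohomologous to a log-integrable cocycle.
\item[(H2)] A number $\delta$ and a sequence of integers $S\to\infty$ along which
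$u_*\mu$ gives mass $1-o(1)$ to a union of at most $2^{\delta S}$ balls of radius
$2^{-S}$.
\item[(H3)] A coordinate $y:X\to\fh$, $D=\dim\fh$, with derivative
$B(\ga,x)=C(\ga x)\rho(\ga)C(x)^{-1}$, where $C:X\to\GL(\fh)$ is measurable.
\item[(H4)] A $\GA$-invariant sub-$\sigma$-algebra $\cB$, with conditional
measures $\mu_x$, such that $y_*\mu_x$ is absolutely continuous for almost all $x$.
\end{itemize}
We also fix $\theta>\delta/D$ and $0<\varepsilon<1/2$.

For a $C^1$ action, cut $X$ into countably many Borel pieces, each relatively
compact in a chart, and use charts with disjoint images. This defines $u$ as in
(H1). It is Lipschitz on each piece, so (H2) holds for every $\delta>\dim\mu$.

\section{Standard Quotients}\label{S:quotients}

\begin{prop}\label{P:quotients}
Let $(X,\mu,\GA)$ be an essentially free, ergodic, irreducible action of a higher
rank lattice. Let $\OA=\OA^{\rm v}(X,\GA)$, or let $\OA=\OA^*(X,\GA)$ if the action
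is aperiodic. If $[\Out\Rel_{X,\GA}:\OA]>n$, then there is an equivariant map
\begin{equation}\label{e:pi}
 \pi=(\pi_1,\dots,\pi_n):X\to\prod_{j=1}^nG/\GA_j
\end{equation}
taking $\mu$ to Haar measure, where each $\GA_j$ is the image of $\GA$ under an
automorphism of $G$.
\end{prop}

The aperiodic case is \cite[Thm~1.2]{Fu}. We check that the argument needs no
aperiodicity.

\begin{proof}
For $T\in\Aut\Rel_{X,\GA}$ define $\alpha_T$ by $T(\ga x)=\alpha_T(\ga,x)T(x)$. By
\cite[Prop.~4.1, Thm~4.2]{Fu} there are $\tau\in\Aut G$ and $\phi:X\to G$ with
$\alpha_T(\ga,x)=\phi(\ga x)^{-1}\tau(\ga)\phi(x)$. Moreover, either $\phi(x)\GA$ is
Haar distributed, or $\phi$ has atomic law and $[T]\in\OA$.

View $G$ inside $\Aut G$ and put $\psi_T=\tau^{-1}\phi$, so that
$\alpha_T(\ga,x)=\psi_T(\ga x)^{-1}\ga\,\psi_T(x)$. This equation determines
$\psi_T:X\to\Aut G$. Indeed, for two solutions $\psi,\psi'$ the law of
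$\psi'\psi^{-1}$ is invariant under conjugation by $\GA$, so $\psi'=\psi$ by
Lemma~\ref{L:Borel}. Consequently
\begin{equation}\label{e:psi}
 \psi_{T'T}(x)=\psi_T(x)\,\psi_{T'}(Tx).
\end{equation}

Choose $T_0={\rm id},T_1,\dots,T_n$ with $[T_kT_j^{-1}]\notin\OA$ for $j\ne k$. For
$j\ge1$ write $\psi_{T_j}(x)=g_j(x)\tau_j^{-1}$ with $g_j(x)\in G$. Put
$\GA_j=\tau_j^{-1}(\GA)$ and $\pi_j(x)=g_j(x)\GA_j$. Each $\pi_j$ is equivariant and
Haar distributed. By Ratner's theorem \cite{Ra}, as extended to lattices in
\cite[Cor.~5.8]{Wi} and \cite[Cor.~1.4]{Sh}, the ergodic measure $\pi_*\mu$ is the
invariant measure on an orbit of a closed subgroup of $G^n$ containing the diagonal
copy of $\GA$. Its Lie algebra $\fl\subset\fg^n$ is invariant under the diagonal $G$
and maps onto each factor. If $\fl$ maps onto each pair of factors, then
$\fl=\fg^n$ because $\fg$ is perfect, and we are done.

Suppose that the image $\fl_{jk}$ in some pair is proper. If the ideal
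$\fl_{jk}\cap(\fg\times0)$ were non-zero, the corresponding normal subgroup would be
ergodic on $G/\GA_j$. Then $\pi_j$ and $\pi_k$ would be independent and
$\fl_{jk}=\fg^2$. So $\fl_{jk}$ is the graph of an automorphism commuting with
$\Ad G$, that is, the diagonal. Hence $(\pi_j,\pi_k)$ takes values in countably many
diagonal $G$-orbits, and $g_j^{-1}g_k$ takes countably many values. By
\eqref{e:psi} so does $\psi_{T_kT_j^{-1}}$. Thus $[T_kT_j^{-1}]\in\OA$, a
contradiction.
\end{proof}

\section{The Scale of Oscillation}\label{S:scale}

Assume (H1)--(H4). Choose independently a point $x$ with law $\mu$, an integer $s$
uniform in $\{1,\dots,S\}$, and uniform shifts in the unit cubes of $V$ and $\fh$.
For $j,t\ge0$ let $\cD_j$ and $\cQ_t$ be the shifted dyadic partitions of $V$ and
$\fh$, of mesh $2^{-j}$ and $2^{-t}$. Two points at distance $r$, chosen
independently of the shift, are separated by $\cD_j$ with probability $O(2^jr)$,
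and similarly for $\cQ_t$.

Let $\cF_j$ be generated by $\cB$, the cube $\cD_j(u(x))$, and the auxiliary
variables, namely $s$ and the shifts. Put $\cF_j=\cF_0$ for $j<0$. A
\emph{$j$-neighbour} of $x$ is a conditionally independent copy of $x$ over $\cF_j$.
It has law $\mu$. Let $m_j$ be the conditional law of $y(x)$ given $\cF_j$, and put
\[
 \ell(x,x')=-\log|y(x)-y(x')|,\qquad q_j(t)=\sum_{Q\in\cQ_t}m_j(Q)^2,\qquad
 N=\lfloor\theta S\rfloor .
\]
In the variable $j$, $m_j$ is a martingale and $q_j(t)\in[0,1]$ is a submartingale.
Limits and tightness refer to $S\to\infty$ along the sequence in (H2). For fixed
$k$, replacing $s$ by $s+k$ changes laws by $o(1)$ in total variation.

\begin{lem}\label{L:basic}
Let $x'$ be an $s$-neighbour of $x$.
\begin{itemize}
\item[(a)] For every measurable real function $F$ on $X$, $F(x')-F(x)\to0$ in
probability. In particular $\ell(x,x')\to\infty$ in probability, and with probability
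$1-o(1)$ the points $x,x'$ lie in the same piece of any fixed countable partition.
\item[(b)] For some $\theta'<\theta$ we have $\Prob(\ell(x,x')\le\theta'S)\to1$.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) is Lusin's theorem, since $u$ is injective and both points have law $\mu$.

For (b) take $\delta/D<\theta''<\theta'<\theta$, $t=\lfloor\theta''S\rfloor$ and
$\eta>0$. Fix the shifts and an atom of $\cB$. The balls in (H2) meet
$O(2^{\delta S})$ cubes of $\cD_S$. For each of these, at most $1/\eta$ cubes
$Q\in\cQ_t$ have $m_S(Q)\ge\eta$. All such $Q$ together have volume
$O(\eta^{-1}2^{\delta S-Dt})=o(1)$. By (H4) and dominated convergence, they contain
$y(x)$ with probability $o(1)$. Hence
\[
 \Ex q_s(t)\le\Ex q_S(t)\le\eta+o(1).
\]
The left side is the probability that $y(x),y(x')$ lie in one cube of $\cQ_t$. Points
with $\ell>\theta'S$ are separated by $\cQ_t$ with probability $o(1)$, so (b) follows.
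\end{proof}

\begin{prop}\label{P:tight}
Let $x',x''$ be conditionally independent $s$-neighbours of $x$. Then the variables
$\ell(x',x'')-\ell(x,x')$ are tight.
\end{prop}

\begin{proof}
Let $\chi(r)=\min(1,(r-1)^+)$. For $f\in C(\bP(\fh))$ and an integer $M\ge1$ consider
\begin{equation}\label{e:kappa}
 \Ex\left[f\bigl([C(x)^{-1}(y(x')-y(x))]\bigr)\,
 \chi\Bigl(\frac{\ell(x',x'')-\ell(x,x')}{M}\Bigr)\right].
\end{equation}
Along a subsequence of $S$ these expressions converge for all $f$ and $M$. They define
measures $\kappa_M$ on $\bP(\fh)$, which decrease to a measure $\kappa$. If tightness
fails, then by exchangeability of $x,x',x''$ we can choose the subsequence so that
$\kappa\ne0$. We show that $\kappa$ is $\rho(\GA)$-invariant, contradicting
\eqref{e:N}.

Fix $\ga$. Add to the auxiliary variables an independently shifted dyadic system
$\tilde\cD_j$. Define $\tilde\cF$ like $\cF_s$, with $\tilde\cD_s(u(\ga x))$ in place of
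$\cD_s(u(x))$, and let $\tilde m$ be the law of $y(x)$ given $\tilde\cF$. If
$\tilde x',\tilde x''$ are conditionally independent copies of $x$ over $\tilde\cF$,
then $(\ga x,\ga\tilde x',\ga\tilde x'')$ has the law of $(x,x',x'')$. By
Lemma~\ref{L:basic}(a) and \eqref{e:diff}, applying $\ga$ changes $\ell$ by a tight
amount and asymptotically moves the direction in \eqref{e:kappa} by $\rho(\ga)$. So the
triple $(x,\tilde x',\tilde x'')$, inserted in \eqref{e:kappa}, produces the measure
$\rho(\ga)^{-1}_*\kappa$.

\smallskip\noindent\emph{Step 1: a quadratic form.}
Let $z_Q$ be the center of $Q$. Let $\cA_x$ consist of the cubes $Q\in\cQ_t$,
$1\le t\le N$, with $2^M\le2^t|z_Q-y(x)|<2^{2M}$. For large $M$ no point lies in more
than $2M$ of them. For a probability measure $m$ on $\fh$ put
\[
 \Psi_x(m)=\frac1M\sum_{Q\in\cA_x}f\bigl([C(x)^{-1}(z_Q-y(x))]\bigr)\,m(Q)^2 .
\]
Let $\ell^*(x',x'')$ count the $t\in[1,N]$ for which $y(x'),y(x'')$ share a cube of
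$\cQ_t$. By Lemma~\ref{L:basic} and the randomness of the shift, $\ell^*-\ell$ is tight,
for both triples. When $\ell(x,x')\ge0$, the number of cubes of $\cA_x$ containing both
$y(x')$ and $y(x'')$ is
\[
 M\chi\bigl((\ell^*(x',x'')-\ell(x,x'))/M\bigr)+O(1).
\]
Seen from $y(x)$, their centers are within angle $O(2^{-M})$ of $y(x')$. Therefore, as
$S\to\infty$ and then $M\to\infty$,
\begin{equation}\label{e:Psi}
 \Ex\Psi_x(m_s)\to\kappa(f),\qquad \Ex\Psi_x(\tilde m)\to\rho(\ga)^{-1}_*\kappa(f).
\end{equation}

\noindent\emph{Step 2: comparison of $m_s$ and $\tilde m$.}
For a signed measure $m$ define the seminorms
\[
 \|m\|^2=\sum_{t=1}^N\sum_{Q\in\cQ_t}m(Q)^2,\qquad
 |m|_M=\sup_{\cA,\,p}\ \frac1M\sum_{Q\in\cA}|m(Q)|\,p(Q).
\]
The supremum is over probability measures $p$ and families
$\cA\subset\bigcup_{t=1}^N\cQ_t$ covering no point more than $2M$ times. Then
$|\Psi_x(m)-\Psi_x(m')|\le2\|f\|_\infty|m-m'|_M$. Also
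\[
 |m|_M\le2\|m\|_{\rm TV},\qquad |m|_M\le\sqrt{2/M}\,\|m\|,
\]
the latter by Cauchy--Schwarz. The martingale $m_j$ satisfies $\|m_j\|^2\le N$. By
orthogonality of its increments and averaging over $s$, both
$\Ex\|m_{s+k}-m_{s-k}\|^2$ and $\Ex\|m_s-m_{s-k}\|^2$ are at most $2k\theta$. Now write
\begin{align*}
 \tilde m-m_{s-k}={}&\bigl(\tilde m-\Ex[m_{s+k}\mid\tilde\cF]\bigr)
 +\Ex[m_{s+k}-m_{s-k}\mid\tilde\cF]\\
 &+\bigl(\Ex[m_{s-k}\mid\tilde\cF]-m_{s-k}\bigr).
\end{align*}

Let $\hat x$ be an $(s+k)$-neighbour of $x$. Consider the event that $x,\hat x$ lie in
different atoms of $\tilde\cF$, and the event that $x,\tilde x'$ lie in different atoms
of $\cF_{s-k}$. By \eqref{e:diff} for $\ga^{\pm1}$ and the independence of the two
shifts, both have probability at most $\eta_k+o(1)$, where $\eta_k\to0$. The second
event controls the mean total variation of the last term. The first event controls that
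of the first term. Indeed, $\tilde m$ is the law of $y(\hat x)$ given the
$\tilde\cF$-atom of $\hat x$, while $\Ex[m_{s+k}\mid\tilde\cF]$ is its law given the
$\tilde\cF$-atom of $x$, and these two atoms have the same distribution. Applying
Jensen's inequality to the middle term, we get
\[
 \Ex|\tilde m-m_s|_M=O\bigl(\sqrt{k/M}+\eta_k\bigr)+o(1).
\]
Let $S$, $M$ and $k$ tend to infinity, in this order. The two limits in \eqref{e:Psi}
are then seen to agree.
\end{proof}

\begin{cor}\label{C:scale}
There are $\cF_j$-measurable integers $\lambda_j$, depending on $S$, such that
$\ell(x,x')-\lambda_s$ is tight for an $s$-neighbour $x'$, and
\[
 \Ex(\lambda_{s+1}-\lambda_s)^{\pm}\le\theta/(1-2\varepsilon).
\]
\end{cor}

\begin{proof}
To each $t\in[1,N]$ attach a switch, initially off. As $j=0,1,\dots$ increases, turn it
on when $q_j(t)\ge1-\varepsilon$ and off when $q_j(t)\le\varepsilon$. Let $\lambda_j$ be
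the number of switches that are on at time $j$. By Doob's upcrossing inequality, a switch
is turned on at most $1/(1-2\varepsilon)$ times on average, and it is turned off no more
often. Summing over $t$ and averaging over $s$ gives the inequality.

Since $q_s(t)=\Prob(\ell^*(x,x')\ge t\mid\cF_s)$, each of the events
$\ell^*\ge\lambda_s$ and $\ell^*\le\lambda_s$ has conditional probability at least
$\varepsilon$. By Proposition~\ref{P:tight}, applied twice, the difference of two
conditionally independent copies of $\ell^*(x,x')$ is tight. Hence so are
$\ell^*-\lambda_s$ and $\ell-\lambda_s$.
\end{proof}

\section{Tangent Measures}\label{S:tangent}

Points of $V\times\fh$ are written $p=(w,v)$. For a measure $\xi$ on $V\times\fh$, its
projection to $V$ is always denoted by $\nu$. Let $\cM$ be the set of $\xi$ such that
$\nu$ is locally finite, $0\in\supp\nu$, and every set $V\times\{v\}$ is null.
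Convergence is tested on bounded continuous functions whose support has bounded
projection to $V$.

Put $\beta(w)=(1-|w|)^+$. Multiplying $\xi\in\cM$ by a constant and dilating $\fh$, we
obtain a unique measure $[\xi]$ with
\[
 \int\beta(w)\,d[\xi]=1,\qquad\int\beta(w)\frac{|v|}{1+|v|}\,d[\xi]=\frac12 .
\]
This normalization is continuous in $\xi$. On pairs $(x,\xi)$ with $\xi$ normalized we
have commuting actions of $\bZ$ and $\GA$:
\[
 Z(x,\xi)=\bigl(x,[(2\oplus1)_*\xi]\bigr),\qquad
 \ga(x,\xi)=\bigl(\ga x,[(A(\ga,x)\oplus B(\ga,x))_*\xi]\bigr).
\]
Define $t_k=t_k(\xi)$ by requiring that $Z^k$ take $\xi$ to a multiple of
$(2^k\oplus2^{t_k})_*\xi$.

A \emph{grid} is a lattice tiling of $V$ by parallelepipeds, in uniformly random
position. Its shape may depend on $x$, and later on $\om$. Given these, the grids under
consideration are independent of $\xi$ and have a jointly translation invariant law. Let
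$\cP$ be a join of finitely many grids and $\cP(0)$ its cell containing $0$. A
\emph{$\cP$-sample} is a point drawn from $\xi$ conditioned on $\cP(0)\times\fh$.

Let $\xi_{x,s}\in\cM$ be the image of the measure
$\mu_x/\mu_x\bigl(u^{-1}\cD_s(u(x))\bigr)$ under
\[
 x'\mapsto\bigl(2^s(u(x')-u(x)),\ 2^{\lambda_s}(y(x')-y(x))\bigr).
\]
Note that $[\xi_{x,s}]$ does not depend on the shifts. We topologize $X$ by means of $u$.

\begin{prop}\label{P:limit}
Along a subsequence, $(x,[\xi_{x,s}])$ converges in law to a random pair
$(x,\xi)\in X\times\cM$ with the following properties.
\begin{itemize}
\item[(a)] Its law is invariant under $Z$ and $\GA$.
\item[(b)] Let $p$ be a $\cP$-sample. Given $x$, translating $\xi$ and all the grids by
$-p$ and normalizing does not change their joint law.
\item[(c)] As $k\to\infty$, $t_k/k$ converges in probability to an integrable variable
$\Theta$ with $\Ex\Theta\le\theta/(1-2\varepsilon)$.
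\end{itemize}
\end{prop}

Property (b) says that the origin behaves like one more independent sample from its cell.
In particular, a property of $(x,\xi)$ holds almost surely if and only if almost surely it
holds for $(x,[\xi-p])$ at $\xi$-almost all $p$. For example, $0\in\supp\xi$.

\begin{proof}
For fixed $R$ and large $k$, the ball of radius $R2^{-s}$ about $u(x)$ lies in
$\cD_{s-k}(u(x))$ with probability close to $1$. For $j\ge0$, the ratio of the
$u_*\mu_x$-masses of $\cD_j(u(x))$ and $\cD_{j+k}(u(x))$ has mean at most $2^{kd}$. Thus
the mass of $\xi_{x,s}$ over any ball about $0$ in $V$ is bounded above and below in
probability. By Corollary~\ref{C:scale}, $\ell-\lambda_s$ is tight for any two points
among $x$ and its $(s-k)$-neighbours. So no mass escapes to infinity in $\fh$, and no
limit charges a set $V\times\{v\}$. Hence $\xi_{x,s}$ converges in law in $\cM$ along a
subsequence, and so does $[\xi_{x,s}]$. Since the law of $x$ is fixed, Lusin's theorem
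allows test functions that are only measurable in $x$.

(a) The map $Z$ replaces $s$ by $s+1$. Now fix $\ga$, and a partition on whose pieces
\eqref{e:diff} holds for $u$ and $y$, and on whose $\ga$-images it holds for $\ga^{-1}$.
Apply Lemma~\ref{L:basic}(a) to $(s-k)$-neighbours. It shows that, over a bounded subset
of $V$, the points outside the piece of $x$ contribute to $\xi_{x,s}$ a mass tending to
$0$ in probability. The same holds at $\ga x$. Since $\mu_{\ga x}=\ga_*\mu_x$ and
$\lambda_s\to\infty$, formula \eqref{e:diff} shows that $[\xi_{\ga x,s}]$ and
$[(A\oplus B)_*\xi_{x,s}]$ are asymptotic in probability.

(b) Exchanging $x$ with an $s$-neighbour preserves the joint law of $x$, $[\xi_{x,s}]$ and
the position of $u(x)$ in its cube. This position is uniform and independent of
$(x,[\xi_{x,s}])$. The boundary of the limiting random cube is almost surely $\nu$-null,
so the identity passes to the limit, where $x$ and its neighbour merge. This proves (b)
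for the unit cubical grid. By $Z$-invariance it holds for cubes of side $2^k$.

Take such a cubical grid independent of the given grids. Conditionally on the whole
configuration seen from the corner of the cube containing $0$, the origin is a sample from
that cube. Conditioning further on its $\cP$-cell gives (b) for the join of $\cP$ with the
cubical grid. As $k\to\infty$, the cube contains $\cP(0)$ with probability tending to $1$.

(c) We may assume that $(\lambda_{s+k+1}-\lambda_{s+k})_{k\ge0}$ converges in law jointly
with the other variables. The limit is a stationary sequence. By Fatou's lemma it obeys
the bounds of Corollary~\ref{C:scale}. Its $k$-th partial sum differs from $t_k$ by the
logarithms of two normalizing dilations, whose laws do not depend on $k$. Apply Birkhoff's
theorem.
\end{proof}

We now change the frames of $V$ and $\fh$, measurably in $x$, so that $A$ is
log-integrable and $B=\rho$, and we normalize $\xi$ again. This changes $t_k$ by a
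coboundary and preserves (a)--(c).

\begin{lem}\label{L:graph}
\begin{itemize}
\item[(a)] Almost surely $\xi$ is the lift of $\nu$ to the graph of a Borel map
$\varphi:V\to\fh$, and $t_k\to\infty$ as $k\to\infty$.
\item[(b)] If $F(x,\xi)$ is a $Z$-invariant function, then almost surely
$F(x,[\xi-p])=F(x,\xi)$ for $\xi$-almost all $p$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $\xi^w$ be the conditional probability measures on $\fh$, and let $E$ be an
ellipsoid centered at $0$. By Besicovitch's differentiation theorem, for $\nu$-almost all
$w$ the $\fh$-marginal of $\xi$ conditioned on $(w+rE)\times\fh$ tends to $\xi^w$ as
$r\to0$. By Proposition~\ref{P:limit}(b), almost surely a limit $\xi^0$ exists at $w=0$,
and it is the same for all preimages of the unit ball under the maps $A(\ga,x)$. So
$\xi^0$ is equivariant up to dilation. Project $\xi^0|_{\fh\setminus0}$ to $\bP(\fh)$ and
take the expectation. The result is $\rho(\GA)$-invariant, so it vanishes by \eqref{e:N}.
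Thus $\xi^0=\delta_0$. This gives $t_k\to\infty$ and, by changing the origin, the graph
property.

(b) Let $p=(w,v)$ be a sample from a large cubical grid. The images of $(x,\xi)$ and
$(x,[\xi-p])$ under $Z^{-k}$ both have the law of $(x,\xi)$. Up to normalization they
differ by the translation $(2^{-k}w,2^{t_{-k}}v)$. This tends to $0$ in probability,
because $t_{-k}$ has the law of $-t_k$. By Lusin's theorem the difference of the two values
of $F$ tends to $0$ in probability. But this difference does not depend on $k$.
\end{proof}

\section{Linearity of Tangent Maps}\label{S:linear}

Let $\om$ be as in Section~\ref{S:gen}, independent of $(x,\xi)$. We write $\sigma$ also
for the skew product $(\om,x,\xi)\mapsto(\sigma\om,\ga_0(x,\xi))$. It preserves the measure
and commutes with $Z$. By Kakutani's random ergodic theorem \cite{Ka}, a $\sigma$-invariant
event does not depend on $\om$. The cocycle $A_n=A(\ga_{n-1}\cdots\ga_0,x)$ has an Oseledets
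splitting $V=V_1\oplus\dots\oplus V_r$, depending on $(\om,x)$, with constant exponents
$\chi_1>\dots>\chi_r$.

\begin{lem}\label{L:product}
Almost surely $\nu$ is a product of measures on $V_1,\dots,V_r$.
\end{lem}

\begin{proof}
Assume $r>1$. It suffices to split $\nu$ along $V_r$ and
$V'=V_1\oplus\dots\oplus V_{r-1}$. Indeed, the factor on $V'$, taken up to a scalar,
inherits the invariance under $Z$, $\sigma$ and change of origin, so the argument can be
repeated.

For joins of grids put
\[
 H(\cP'\mid\cP)=\Ex\log\frac{\nu(\cP(0))}{\nu(\cP(0)\cap\cP'(0))}.
\]
By Proposition~\ref{P:limit}(b), this is the mean Shannon entropy of $\cP'$ for $\nu$
conditioned on $\cP(0)$, and the usual rules for conditional entropy apply. Choose
orthonormal bases of $V_r$ and $V'$ measurably. Let $\cE_k$ and $\cG_k$ be the partitions
of $V$ given by independently shifted dyadic cubes of mesh $2^{-k}$ in $V_r$ and in $V'$.
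Consider the conditional mutual information
\[
 I_k=H(\cE_k\mid\cE_0\vee\cG_0)-H(\cE_k\mid\cE_0\vee\cG_k)\ge0.
\]
The chain rule and $Z$-invariance give $I_{k+l}\ge I_k+I_l$. We show that $I_k=o(k)$, so
that all $I_k$ vanish.

Let $n=\lceil2k/(\chi_{r-1}-\chi_r)\rceil$ and $g=2^{-\lfloor\chi_rn\rfloor}A_n$. By
$L^1$-convergence in the subadditive ergodic theorem, the variable
\[
 e=\log^+\|g|_{V_r}\|+\log^+\|(g|_{V_r})^{-1}\|+\log^+\|2^k(g|_{V'})^{-1}\|
\]
has mean $o(k)$. Let $\cE'_j,\cG'_j$ be the $g$-preimages of independent partitions of the
same kind at the image point. Invariance under $\sigma^nZ^{-\lfloor\chi_rn\rfloor}$ gives
\begin{align*}
 H(\cE_k\mid\cE_0\vee\cG_0)&=H(\cE'_k\mid\cE'_0\vee\cG'_0)\\
 &\le H(\cE_0\vee\cG_k\mid\cE'_0\vee\cG'_0)+H(\cE_k\mid\cE_0\vee\cG_k)
 +H(\cE'_k\mid\cE_k\vee\cG_k).
\end{align*}
In the first and last terms, a cell of the conditioning partition meets $O(2^{de})$ cells
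of the other one. So these terms are $o(k)$, as required.

Thus $\nu$ is a product on the random unit box about $0$. By $Z$-invariance it is a product
on arbitrarily large random boxes, and hence on $V$.
\end{proof}

For a real number $b\notin\{\chi_i\}$ let $V^+$ and $V^-$ be the sums of the $V_i$ with
$\chi_i>b$ and $\chi_i<b$. Write $w=w^++w^-$, and $\varphi=\varphi^++\varphi^-$ according to
$\fh=\fh^+\oplus\fh^-$. Let $\Omega_b^\pm$ be the event that $\varphi^\pm$ agrees
$\nu$-almost everywhere with a function of $w^\pm$. These events are invariant under $Z$
and $\sigma$.

\begin{lem}\label{L:cut}
Almost surely $\Omega_b^+\cap\Omega_b^-$ occurs for some $b$.
\end{lem}

\begin{proof}
Let $\alpha$ be the smallest positive exponent of $\rho$, which exists by
Lemma~\ref{L:walk}. Put $g_n=2^{-\lfloor bn\rfloor}A_n$. The measure preserving map
$\Phi=\sigma^nZ^{-\lfloor bn\rfloor}$ takes $\xi$ to a multiple of its image under
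\[
 g_n\oplus2^{-\tau_n(b)}\rho_n ,
\]
and this defines $\tau_n(b)$. We claim that, as $n\to\infty$,
\begin{equation}\label{e:cut}
 \Prob\bigl(\{\tau_n(b)\le\tfrac23\alpha n\}\setminus\Omega_b^+\bigr)\to0,\qquad
 \Prob\bigl(\{\tau_n(b)\ge\tfrac13\alpha n\}\setminus\Omega_b^-\bigr)\to0 .
\end{equation}

For $R,j\in\bZ$ let $\cP_{R,j}$ be the product of a cubical grid of mesh $2^{-j}$ on $V^+$
and one of mesh $2^R$ on $V^-$. With $(w,v)$ a $\cP_{R,j}$-sample, put
\[
 \Delta_R=\lim_{j\to\infty}\Ex\bigl[\min(1,|v^+|)\bigm|\om,x,\xi\bigr].
\]
By Lemma~\ref{L:product}, $\nu=\nu^+\times\nu^-$. Move the origin to a $\xi$-typical point
$(w_0,v_0)$. By martingale convergence the limit then exists. Up to the normalizing
dilation, it is the mean of $\min(1,|\varphi^+(w_0^++w^-)-\varphi^+(w_0)|)$, where $w^-$ is
drawn from $\nu^-$ on the random cell of $w_0^-$. So $\Delta_R$ exists almost surely. The
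event that $\Delta_R=0$ for all $R$ is $Z$-invariant. By Lemma~\ref{L:graph}(b), on this
event the same holds for almost every origin, so the event is contained in $\Omega_b^+$.
For the first half of \eqref{e:cut} it therefore suffices to prove, for fixed $R$, that
\begin{equation}\label{e:Delta}
 \Ex\bigl[\Delta_R\,;\ \tau_n(b)\le\tfrac23\alpha n\bigr]\to0 .
\end{equation}

Let $\cC$ be the $g_n$-preimage of an independent unit grid. Since $g_n$ contracts $V^-$,
the probability that $\cP_{R,j}(0)\subset\cC(0)$ tends to $1$ as $j\to\infty$ and then
$n\to\infty$. So we may take $(w,v)$ to be a $(\cP_{R,j}\vee\cC)$-sample.

Fix $\eta>0$. Given $\xi$ and $\cC(0)$, let $a_n$ be the least number such that two
independent $\cC$-samples satisfy $|\rho_n(v_1-v_2)|>a_n$ with probability at most $\eta$.
By $\Phi$-invariance, the law of $2^{-\tau_n(b)}a_n$ does not depend on $n$. Let $(w',v')$
be a further $\cC$-sample. By Proposition~\ref{P:limit}(b), this point forms a pair of
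independent samples from the $\cC$-cell both with the origin and with $(w,v)$. Hence
\[
 \Prob(|\rho_nv|>2a_n)\le2\eta .
\]
Oseledets' theorem gives $|\rho_nv|\ge2^{\alpha n-o(n)}|v^+|$, uniformly in $v$. So when
$\tau_n(b)\le\frac23\alpha n$ we have $|v^+|\le2^{-\alpha n/4}$, outside an event of
probability $2\eta+o(1)$, uniformly in $j$. This proves \eqref{e:Delta}.

For the second half of \eqref{e:cut}, run the same argument at the image point with
$\Phi^{-1}$, exchanging the signs $\pm$. The map $g_n^{-1}$ contracts $V^+$, and
$|2^{\tau_n(b)}\rho_n^{-1}v|\ge2^{\tau_n(b)-o(n)}|v^-|$. Since $\Omega_b^-$ is
$\Phi$-invariant, the claim follows.

Now choose $b_0<\dots<b_m$ outside $\{\chi_i\}$, with $b_0<\chi_r$, $b_m>\chi_1$, and gaps
at most $K/m$, where $K$ is independent of $m$. The variable
$|\tau_n(b_{i+1})-\tau_n(b_i)|$ has the law of $|t_k|$ with $k=(b_{i+1}-b_i)n+O(1)$. By
Proposition~\ref{P:limit}(c), the probability that one of these $m$ differences exceeds
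$\alpha n/3$ has upper limit at most
\[
 m\,\Prob\bigl(|\Theta|\ge\alpha m/(4K)\bigr)
\]
as $n\to\infty$. This bound tends to $0$ as $m\to\infty$, because $\Theta$ is integrable.

If no difference exceeds $\alpha n/3$, then either $\tau_n(b_0)\ge\frac13\alpha n$, or
$\tau_n(b_m)\le\frac23\alpha n$, or some $\tau_n(b_i)$ lies in
$[\frac13\alpha n,\frac23\alpha n]$. The events $\Omega^+_{b_0}$ and $\Omega^-_{b_m}$ hold
trivially. In each of the three cases \eqref{e:cut} gives the conclusion, up to an event of
probability $o(1)$.
\end{proof}

\begin{thm}\label{T:linear}
Assume {\rm(H1)--(H4)}. Almost surely the linear span of $\supp\xi$ is the graph of a
non-zero linear map $\varphi:U\to\fh$, where $U$ is the span of $\supp\nu$. Moreover
$D\le\delta$.
\end{thm}

\begin{proof}
Let $L\subset V\times\fh$ be the closed group of translations that preserve $\xi$ up to a
scalar. Since $\xi$ is carried by a graph, $L\cap(0\times\fh)=0$. Let $L^0$ be the identity
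component, and consider the distance from $0$ to $L\setminus L^0$, an element of
$(0,\infty]$. The map $Z^{-k}$ multiplies it by at most $\max(2^{-k},2^{t_{-k}})$, which
tends to $0$ in probability. As its law is $Z$-invariant, the distance is infinite. So $L$
is a linear subspace.

There are only finitely many distinct events $\Omega_b^+\cap\Omega_b^-$, and they do not
depend on $\om$. Fix a typical $(x,\xi)$. By Lemmas~\ref{L:product} and~\ref{L:cut} there is
one $b$ such that, for almost all $\om$,
\[
 \xi=\xi^+\times\xi^-\quad\text{on}\quad W^+\oplus W^-,\qquad W^\pm=V^\pm\oplus\fh^\pm .
\]
Let $\Pi_\om$ project onto $W^+$ along $W^-$. Replacing $\om$ by $\om'$ leaves $W^-$
unchanged, and replaces $W^+$ by the graph of a linear map $J:W^+\to W^-$. Thus
$\Pi_{\om'}-\Pi_\om=J\Pi_\om$.

Compare the conditional measures on $a+W^-$ given by the two product decompositions. For
$\xi^+$-almost all $a$, the measure $\xi^-$ is proportional to the translate by $Ja$ of a
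fixed measure. So $J(a-a_1)\in L$ for almost all $a,a_1$. Since $L$ is closed and
$0\in\supp\xi^+$, we get $J(\supp\xi^+)\subset L$. If $W$ is the span of $\supp\xi$, it
follows that
\[
 (\Pi_{\om'}-\Pi_\om)W\subset L\quad\text{for almost all }(\om,\om').
\]
Let $(0,v)\in W$. Then $(0,P_{\om'}v-P_\om v)$ lies in $L\cap(0\times\fh)=0$ almost surely,
and $v=0$ by Lemma~\ref{L:walk}. Hence $W$ is the graph of a linear map $\varphi$. It is
non-zero because $\xi(V\times0)=0$.

The map $Z^k$ replaces $\varphi$ by $2^{t_k-k}\varphi$ and preserves the law of
$\|\varphi\|\in(0,\infty)$. So $t_k-k$ is tight and $\Theta=1$. By
Proposition~\ref{P:limit}(c), $1\le\theta/(1-2\varepsilon)$. Since $\theta>\delta/D$ and
$\varepsilon$ were arbitrary, $D\le\delta$.
\end{proof}

\section{Proofs of Theorems \ref{T:main}--\ref{T:factor}}\label{S:proofs}

\subsection*{Proof of Theorem~\ref{T:factor}}
Take $u$ as at the end of Section~\ref{S:gen}, any $\delta>\dim\mu$, and the trivial
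$\sigma$-algebra $\cB$. Let $y$ be the quotient map followed by piecewise charts of
$H/\Lambda$. In a right-invariant frame the derivative of an affine map is its linear part,
so (H3) holds. Haar measure gives (H4). By Theorem~\ref{T:linear}, $\dim H\le\delta$. \qed

\medskip
For the finer statements we treat the components of \eqref{e:pi} one at a time.

\begin{lem}\label{L:flag}
Let an ergodic $C^1$ action of a higher rank lattice have a quotient \eqref{e:pi} with Haar
measure. Over some measure preserving extension of $X$ there are equivariant subspaces
$V\supset U_1\supset\dots\supset U_{n+1}$ and linear maps $\varphi_{j,i}:U_j\to\fg_i$,
$j\le n$, each equivariant up to scalars, such that:
\begin{itemize}
\item[(a)] The map $(\varphi_{j,i})_i:U_j\to\fg$ is onto and vanishes on $U_{j+1}$.
\item[(b)] If $U_{n+1}=0$ almost surely and $\pi$ is not finite-to-one (mod $0$), then
$X\times\bP(V)$ carries an invariant probability measure projecting to $\mu$.
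\end{itemize}
\end{lem}

\begin{proof}
Let $\cB_j$ be generated by $\pi_1,\dots,\pi_j$, with $\cB_0$ trivial. Lift $\pi_j$ to $G$ by
a Borel section, project to $G_i$, and apply piecewise charts. This gives a
$\cB_j$-measurable map $y_{j,i}:X\to\fg_i$. On the pieces of a countable partition, $\ga$
acts on the lift by left multiplication by $\ga$ and right multiplication by a fixed element
of $\GA_j$. So $(y_{j,i},\cB_{j-1})$ satisfies (H3) and (H4) with $\rho=\Ad|_{\fg_i}$.
Condition \eqref{e:N} holds by Lemma~\ref{L:Borel}.

Form the tangent measures $\xi_{j,i}$ jointly, along one subsequence. For fixed $j$ their
projections to $V$ are proportional to one measure $\nu_j$. Include also the tangent measure
$\nu_{n+1}$ on $V$ for $\cB_n$, constructed in the same way with the $\fh$-coordinate
omitted. The proof of Proposition~\ref{P:limit}(a) shows that the joint law is invariant
under $Z$ and $\GA$. Let $U_j$ be the span of $\supp\nu_j$, and let $\varphi_{j,i}\ne0$ be
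given by Theorem~\ref{T:linear}.

(a) Let $\xi_{x,s}$ be the measure built from $(y_{j,i},\cB_{j-1})$, and let $x'$ be an
$s$-neighbour of $x$ \emph{with respect to $\cB_j$}. The points $x,x'$ have the same atom of
$\cB_{j-1}$, the same cube, the same $\lambda_s$ and the same value of $y_{j,i}$. Hence
\[
 \xi_{x',s}=\xi_{x,s}-(w,0),\qquad w=2^s(u(x')-u(x)),
\]
and this measure has the same law as $\xi_{x,s}$. In the limit its support therefore contains
$0$, while $w$ becomes a sample from $\nu_{j+1}$ in a random cell about $0$. By
$Z$-invariance, $\supp\nu_{j+1}\times\{0\}\subset\supp\xi_{j,i}$. Thus
$U_{j+1}\subset\ker\varphi_{j,i}\subset U_j$.

We show by induction on $i$ that $(\varphi_{j,1},\dots,\varphi_{j,i})$ is onto. The image of
$\bigcap_{i'<i}\ker\varphi_{j,i'}$ under $\varphi_{j,i}$ is an equivariant subspace of
$\fg_i$. By Lemma~\ref{L:Borel} it is $0$ or $\fg_i$. Where it is $0$, we can write uniquely
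$\varphi_{j,i}=\sum_{i'<i}\psi_{i'}\varphi_{j,i'}$, with some
$\psi_{i'}\in{\rm Hom}(\fg_{i'},\fg_i)$ non-zero. The line of $\psi_{i'}$ is equivariant, but
${\rm Hom}(\fg_{i'},\fg_i)$ has no non-zero $G$-fixed vector. By Lemma~\ref{L:Borel} this case
has probability zero.

(b) Let $\mu_x$ be the conditional measures for $\cB_n$. By ergodicity $\mu_x(\{x\})$ is
constant, and by assumption it is $0$. Since $\nu_{n+1}$ is a point mass, for each $R$ the
ratio of the $u_*\mu_x$-masses of the balls of radii $R2^{-s}$ and $R^{-1}2^{-s}$ about $u(x)$
tends to $1$ in probability. Let $x'$ be an $s$-neighbour of $x$. By \eqref{e:diff} and
Lemma~\ref{L:basic}(a), the laws of $(\ga x,\ga x')$ and $(x,x')$ are then at total variation
distance $o(1)$. So any limit law of $(x,[u(x')-u(x)])$ is invariant.
\end{proof}

\subsection*{Proof of Theorems~\ref{T:main}, \ref{T:mult} and \ref{T:periodic}}
Let $\OA$ be as in Proposition~\ref{P:quotients}, and suppose that its index exceeds a positive
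integer $n$. Then the quotient \eqref{e:pi} exists.

\smallskip\noindent\emph{The bound.}
The linear part of the diagonal action is the representation $\fg^n$, which satisfies
\eqref{e:N} by Lemma~\ref{L:Borel}. Theorem~\ref{T:factor} gives $n\dim G\le\dim\mu$. This
proves \eqref{e:main}.

\smallskip\noindent\emph{The case of equality.}
Suppose that $n\dim G=\dim X$. Counting dimensions in Lemma~\ref{L:flag}(a) gives
\[
 U_1=V,\qquad U_{j+1}=\bigcap_i\ker\varphi_{j,i},\qquad U_{n+1}=0 .
\]
Assume that $\pi$ is not finite-to-one. Join the measure from Lemma~\ref{L:flag}(b) with the
extension in that lemma, independently over $X$. This gives an equivariant line $[w]$ in $V$.
Take the largest $j$ with $w\in U_j$, and then the least $i$ with $\varphi_{j,i}(w)\ne0$. These
indices are invariant, and the line $[\varphi_{j,i}(w)]$ is equivariant. So some $\bP(\fg_i)$
carries a non-zero finite $\GA$-invariant measure, contrary to Lemma~\ref{L:Borel}.

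\smallskip\noindent\emph{The multiplicity.}
Use the frame in \eqref{e:FM}, and let $K$ be the compact group containing the values of $c$.
If $\dim U_j=k$, the pair $(U_j,[\varphi_{j,i}])$ is encoded by two lines. The first is
$\bigwedge^kU_j\subset\bigwedge^kV$. The second is its contraction with $\varphi_{j,i}$, a line
in $\bigwedge^{k-1}V\otimes\fg_i$. Translate both by an independent Haar distributed element of
$K$. Since $K$ centralizes $\mathsf r(\tilde G)$, the resulting law is $\tilde\GA$-invariant.
By Lemma~\ref{L:Borel} the translated lines are fixed by $\tilde G$, and hence so are the
original ones.

Thus $U_1,\dots,U_n$ are subrepresentations of $\mathsf r$, and the $\varphi_{j,i}$ are
intertwining maps. By Lemma~\ref{L:flag}(a) and complete reducibility, $\mathsf r$ contains
$\fg^n$. Hence $n\le m$. \qed

\end{document}
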